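\documentclass[reqno,12pt]{amsart}

\parskip = \medskipamount
\usepackage{amssymb}
\usepackage[margin=1.25in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\cl}{\overline}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem*{corB}{Corollary B}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{rem}{Remark}

\begin{document}

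\title{A Weyl Law in Short Windows for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\lambda_i)$ be the variational spectrum of the $p$-Laplacian on a compact Riemannian manifold $(X^n,g)$. We prove that the number of frequencies $\lambda_i^{1/p}$ in a window $[\mu,\mu+s)$ agrees with the Weyl prediction up to a relative error $O(s^{-2/3})$, uniformly in $\mu\ge 0$. Thus the Weyl law holds in all windows whose length tends to infinity, however slowly. In particular,
\[
\#\{i:\, \lambda_i<\lambda\} = c\vol(X)\lambda^{n/p} + O\big(\lambda^{(n-2/3)/p}\big),
\]
the multiplicities are $O(\lambda^{(n-1)/p})$, and consecutive frequencies are a bounded distance apart. This strengthens a theorem of Mazurowski. On smooth Euclidean domains we obtain the remainder $O(\lambda^{(n-1)/p}\log\log\lambda)$.
\end{abstract}

\maketitle

\section{Introduction}

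For the eigenvalues $\lambda_i$ of the Laplacian on a closed Riemannian manifold $(X^n,g)$, the sharp form of the Weyl law is
\[
\#\{i:\, \lambda_i<\mu^2\} = c_n\vol(X)\mu^n + O(\mu^{n-1}).
\]
This is due to Levitan \cite{L}, Avakumovi\'c \cite{A} and H\"ormander \cite{H}; see Seeley \cite{S} for the case with boundary. It implies that the frequencies $\sqrt{\lambda_i}$ have the expected density in a window $[\mu,\mu+s)$ as soon as $s\to\infty$, no matter how small $s$ is compared with $\mu$. The proofs use linear tools such as the wave equation. The classical variational method gives less. On a smooth domain in $\R^n$, for example, it leads to Courant's remainder $O(\mu^{n-1}\log\mu)$ \cite{C}.

For the $p$-Laplacian $\Delta_p u=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$ the linear tools are not available. Friedlander \cite{F} bounded the counting function of the min-max eigenvalues above and below by multiples of $\lambda^{n/p}$ and conjectured an asymptotic formula. Mazurowski \cite{M}, building on Gromov \cite{G} and Liokumovich, Marques and Neves \cite{LMN}, proved such a formula for the eigenvalues defined with the cohomological index. Like him, we call these the variational spectrum. His theorem says that on a closed manifold
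\begin{equation}\label{maz}
\#\{i:\, \lambda_i<\mu^p\} = c\vol(X)\mu^n+o(\mu^n),
\end{equation}
where $c=c(n,p)\in(0,\infty)$. Bobkov \cite{B} recently obtained the analogous law for the cogenus eigenvalues of a Lipschitz domain. These results come with no rate, and they count the frequencies in $[\mu,\mu+s)$ only when $s$ is at least of the order of $\mu$. Our main theorem reaches the same windows as the linear theory. Throughout, $n\ge 2$, $1<p<\infty$, and $c$ is the constant in \eqref{maz}.

\begin{customthm}{A}
Let $(X^n,g)$ be a smooth compact Riemannian manifold, either closed or with a Dirichlet or Neumann condition on its boundary. Let $(\lambda_i)$ be the variational spectrum of $\Delta_p$ on $X$ and put $N(\mu)=\#\{i:\,\lambda_i<\mu^p\}$. There is a constant $C=C(X,g,p)$ such that
\[
\Big| N(\mu+s)-N(\mu)-c\vol(X)\big((\mu+s)^n-\mu^n\big)\Big| \le C s^{1/3}(\mu+s)^{n-1}
\]
for all $\mu\ge 0$ and $s\ge 1$. If $X$ has boundary, then its Neumann and Dirichlet counting functions differ by $O(\mu^{n-1})$.
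\end{customthm}

\begin{corB}
In the setting of Theorem A the following hold.
\begin{enumerate}
\item[(i)] $N(\mu)=c\vol(X)\mu^n+O(\mu^{n-2/3})$ as $\mu\to\infty$.
\item[(ii)] Uniformly in $\mu\ge0$ and $s\ge 1$,
\[
\frac{N(\mu+s)-N(\mu)}{c\vol(X)\big((\mu+s)^n-\mu^n\big)} = 1+O(s^{-2/3}).
\]
\item[(iii)] A number $\lambda\ge 1$ occurs at most $C\lambda^{(n-1)/p}$ times in the sequence $(\lambda_i)$, and $\lambda_{i+1}^{1/p}-\lambda_i^{1/p}\le C$ for every $i$.
\end{enumerate}
\end{corB}

On the round sphere with $p=2$, the frequencies are $\sqrt{\ell(\ell+n-1)}$ and their multiplicities have order $\ell^{n-1}$. There the quotient in (ii) does not tend to $1$ for any fixed $s$, and both bounds in (iii) are attained up to constants. So the range of windows and the bounds in (iii) cannot be improved in general. We do not claim that the exponent in (i) is optimal. It is not when $p=2$, and we have been unable to decide whether the remainder $O(\mu^{n-1})$ holds on curved manifolds when $p\ne 2$. For Euclidean domains we come within a double logarithm of it.

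\begin{customthm}{C}
Let $U\subset\R^n$ be a bounded open set with smooth boundary. For both the Dirichlet and the Neumann variational spectrum of $\Delta_p$ on $U$,
\[
\#\{i:\, \lambda_i<\mu^p\}=c\vol(U)\mu^n+O(\mu^{n-1}\log\log\mu).
\]
For every $p$, this statement is false with $o(\mu^{n-1})$ as the remainder.
\end{customthm}

We work in the framework of \cite{G} and \cite{M}, from which we take the domain monotonicity inequalities and the existence of $c$. In those papers the Neumann and Dirichlet problems are compared by cutting functions off near the boundary (see \cite{M}, Lemma 9.1). The main step here is to pay for the cutoff by first stretching the domain along the gradient of a function that is convex away from a sparse family of walls. This moves the frequency by only $O(1)$ and the index by only $O(\mu^{n-1})$. The use of a convex function is modeled on Morawetz multipliers \cite{Mo}. We then trade a change of frequency for a dilation of each simplex in a nearly flat triangulation. The mesh is chosen according to the length of the window, and not its position.

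\section{Preliminaries: The Counting Functions}

Let $\ind$ be the $\Z_2$-cohomological index of Fadell and Rabinowitz \cite{FR}, normalized so that $\ind(\emptyset)=0$ and $\ind(\R^m\setminus\{0\})=m$. We use it for open symmetric subsets of Banach spaces that do not contain the origin. It has the following properties (\cite{M}, Propositions 4.1 and 4.2).
\begin{enumerate}
\item[(I1)] If there is an odd continuous map $A\to B$, then $\ind(A)\le\ind(B)$.
\item[(I2)] $\ind(A\cup B)\le\ind(A)+\ind(B)$.
\item[(I3)] The join satisfies $\ind(A*B)\ge\ind(A)+\ind(B)$.
\end{enumerate}

For an open set $U$ with a Riemannian metric $g$, put
\[
\A_U(\mu)=\{u\in W^{1,p}(U):\, \|du\|_{L^p}<\mu\|u\|_{L^p}\},\qquad N_U(\mu)=\ind \A_U(\mu).
\]
Replacing $W^{1,p}$ by $W^{1,p}_0$ defines $\A^0_U$ and $N^0_U$. We write $N_{U,g}$ when the metric needs to be shown. Note that our variable is the frequency $\mu$, whereas \cite{M} uses $\lambda=\mu^p$.

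The variational eigenvalue $\lambda_k$ is the infimum, over symmetric sets of index at least $k$, of the supremum of $\|du\|^p_{L^p}/\|u\|^p_{L^p}$. The functions $N_U(\mu)$ and $N^0_U(\mu)$ count the Neumann and Dirichlet variational eigenvalues below $\mu^p$; see \cite{PAO}, Theorem 4.6, and \cite{M}, Sections 2 and 3. Indeed, singular cycles have compact support, so $N_U$ and $N_U^0$ are continuous from the left. The remainders are
\[
R_U(\mu)=N_U(\mu)-c\vol(U)\mu^n,\qquad R^0_U(\mu)=N^0_U(\mu)-c\vol(U)\mu^n.
\]
The only asymptotic result that we take as known is the following.

\begin{theorem}[\cite{M}, Theorem 6.3]\label{weyl}
If $U\subset\R^n$ is a bounded open set with Lipschitz boundary, then $R_U^0(\mu)=o(\mu^n)$ as $\mu\to\infty$.
\end{theorem}

We say that $U_1,\dots,U_m$ partition $U$ if they are disjoint open subsets of $U$ whose union has full measure. In that case
\begin{equation}\label{brack}
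\sum_i N^0_{U_i}(\mu)\le N^0_U(\mu)\le N_U(\mu)\le\sum_i N_{U_i}(\mu).
\end{equation}
These are Propositions 5.2 and 7.2 of \cite{M}, whose proofs work for any metric. The first inequality follows from (I1) and (I3) by taking convex combinations of functions with disjoint supports. The last follows from (I1) and (I2), because each $u\in\A_U(\mu)$ restricts to an element of some $\A_{U_i}(\mu)$. Also, $N^0_U$ increases with $U$.

Comparing Rayleigh quotients gives $N_{U,t^2g}(\mu)=N_{U,g}(t\mu)$ for $t>0$, and
\begin{equation}\label{metric}
\Theta^{-1}g\le g'\le \Theta g\quad\Longrightarrow\quad N_{U,g'}(\mu)\le N_{U,g}(\Theta^{n+1}\mu).
\end{equation}
The same statements hold for $N^0$.

\section{Preliminaries: Linear Constraints}

Imposing $m$ linear conditions costs at most $m$ in the index, in the following sense.

\begin{lem}\label{codim}
Let $A$ and $A'$ be open symmetric subsets of Banach spaces $Y$ and $Y'$, not containing the origin. Let $G\colon Y\to Y'$ and $\Lambda\colon Y\to\R^m$ be bounded linear maps with $G(A\cap\ker\Lambda)\subset A'$. Then $\ind(A)\le\ind(A')+m$.
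\end{lem}

\begin{proof}
The open symmetric sets $A\cap G^{-1}(A')$ and $A\setminus\ker\Lambda$ cover $A$. They have odd continuous maps to $A'$ and $\R^m\setminus\{0\}$ respectively. Now use (I1) and (I2).
\end{proof}

Our conditions will always be that certain averages vanish. If $V\subset\R^n$ is bounded, open and convex, and $\int_V u\,dx=0$, then
\begin{equation}\label{poin}
\int_V|u|^p\,dx\le 2^n(\diam V)^p\int_V|Du|^p\,dx.
\end{equation}
Here and below $D$ denotes Euclidean derivatives. To obtain this standard inequality, bound $|u(x)|^p$ by the average of $|u(x)-u(y)|^p$ over $y$, integrate $Du$ along the segment $tx+(1-t)y$, and change variables in $x$ when $t\ge1/2$ and in $y$ when $t<1/2$.

\begin{lem}\label{crude}
Let $V\subset\R^n$ be open and convex with $\diam V\le K$. If $V$ lies between two parallel hyperplanes at distance $\ell$, then
\[
N_V(\mu)\le C(n,K)(1+\mu)^{n-1}(1+\ell\mu).
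\]
In particular, $N_V(\mu)\le C(n,K)(1+\mu)^n$.
\end{lem}

\begin{proof}
Take a grid of cubes $Q$ of side $(2^n\sqrt n(1+\mu))^{-1}$. The number of cubes meeting $V$ obeys the stated bound. By \eqref{poin}, no element of $\A_V(\mu)$ has mean zero on every $V\cap Q$. Apply Lemma \ref{codim} with $A'=\emptyset$.
\end{proof}

\begin{defn}
A $K$-polytope is an open convex polytope $P\subset\R^n$ with at most $K$ facets and diameter at most $K$. A $K$-metric on $P$ is a $K$-Lipschitz field $g$ of symmetric matrices on $\cl P$ with $K^{-1}I\le g\le KI$.
\end{defn}

A $K$-polytope may be arbitrarily thin. In Sections \ref{comp}--\ref{simp}, the constants $C$ and those implied by $O(\cdot)$ depend only on $n$, $p$ and $K$.

\section{The Neumann--Dirichlet Comparison Inequality}\label{comp}

This section proves the estimate on which the rest of the paper depends.

\begin{prop}\label{key}
Let $g$ be a $K$-metric on a $K$-polytope $P$. Then for all $\mu\ge 0$,
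\[
N_{P,g}(\mu)\le N^0_{P,g}(\mu+C)+C(1+\mu)^{n-1}.
\]
\end{prop}

We will rescale so that the frequency is $1$ and the polytope has size $L$. We would like to have a convex function with bounded gradient that is uniformly convex near $\bd P$. No such function exists along a long facet. The next lemma says that convexity needs to fail, beyond an error $O(1/L)$, only on a set of volume $O(L^{n-1})$. Its proof is an explicit construction, which we postpone to Section \ref{cons}.

\begin{lem}\label{convex}
Given $\eps\in(0,1)$ and $K$, there are positive constants $\gamma_0$ and $M$, depending only on $n$, $K$ and $\eps$, with the following property. Let $L\ge1$, and let $P$ be an open convex polytope with at most $K$ facets and diameter at most $L$. Then there are a smooth function $\phi$ and Lipschitz functions $\gamma>0$ and $\omega\ge0$ on $\cl P$ such that
\begin{enumerate}
\item[(a)] $|D\phi|+|D^2\phi|+\gamma+\omega\le\eps$;
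\item[(b)] $D^2\phi\ge(\gamma-\omega-K/L)I$ and $|D^3\phi|\le\eps\gamma+\omega$;
\item[(c)] $|D\gamma|\le\eps\gamma$ and $|D\omega|\le\omega$ almost everywhere;
\item[(d)] $\gamma\ge\gamma_0$ wherever $\dist(\cdot,\bd P)\le 3$;
\item[(e)] the set $\{\omega>\eps\gamma\}$ meets at most $ML^{n-1}$ cubes of the unit grid.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{crude} and \eqref{metric} we may suppose that $\mu$ is large. Extend $g$ to $\R^n$ using the nearest point projection onto $\cl P$, and mollify at scale $1/\mu$. The resulting metric $g'$ satisfies
\[
K^{-1}I\le g'\le KI,\quad |g'-g|\le C/\mu,\quad |Dg'|\le C,\quad |D^2g'|\le C\mu.
\]
By \eqref{metric}, passing between $g$ and $g'$ shifts frequencies of size $\mu$ by $O(1)$. So it is enough to prove the inequality for $g'$ at a frequency $\mu'=\mu+O(1)$. Dilate by $\mu'$, put $L=K\mu'$, and call the new polytope and metric $P$ and $g$ again. Now $\diam P\le L$ and $|Dg|+|D^2g|\le C/L$, and we must show for large $L$ that
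\begin{equation}\label{goal}
N_P(1)\le N^0_P(1+C/L)+CL^{n-1}.
\end{equation}
Take $\phi,\gamma,\omega$ from Lemma \ref{convex}, with a small $\eps=\eps(n,p,K)$ to be fixed in Step 2. The constants that appear before then do not depend on $\eps$.

\emph{Step 1: Stretching the domain.} Define $\Phi(x)=x+g(x)^{-1}D\phi(x)$ and write $H=D^2\phi$. By (a),
\[
D\Phi=I+g^{-1}H+O(1/L),\qquad |D^2\Phi|\le C(|D^3\phi|+1/L).
\]
For small $\eps$ and large $L$ we have $|\Phi(x)-x|\le1$ and $|D\Phi-I|\le1/2$. Since $P$ is convex, $\Phi$ is a diffeomorphism from $P$ onto its image. By (b), the metric $\tilde g=\Phi^*g$ satisfies
\[
\tilde g=g+2H+Hg^{-1}H+O(1/L)\ge\big(1+2\gamma/K-2K\omega-C/L\big)g.
\]
We have $\log(1+x-y)\ge x/2-2y$ for $x,y\in[0,1/2]$. Hence, with $\alpha=p/(8K)$, every covector $\xi$ satisfies
\begin{equation}\label{stretch}
|\xi|^p_{\tilde g}\le \exp\big(-4\alpha\gamma+2pK\omega+C/L\big)\,|\xi|^p_g.
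\end{equation}
Put $\beta=\eps\gamma+\omega+1/L$. By (b) again, the Jacobian $J=d\vol_{\tilde g}/d\vol_g$ satisfies $|D\log J|\le C\beta$.

\emph{Step 2: Adjusting the amplitude.} Given $u\in W^{1,p}(P)$, set
\[
\rho=\exp\big(2\alpha\gamma-(2pK+2)\omega\big),\qquad a=(\rho/J)^{1/p},\qquad w=au.
\]
Then $1/2\le\rho\le2$, and $|D\log a|\le C\beta$ by (c). Convexity of the $p$-th power gives
\begin{equation}\label{elem}
(x+ty)^p\le(1+t)^{p-1}(x^p+ty^p)\qquad\text{for } x,y,t\ge0.
\end{equation}
Taking $t=\beta/p$, we find that $|du+u\,d\log a|_g^p\le e^\beta(|du|_g^p+C\beta|u|^p)$. If $\eps\le\alpha$, then this and \eqref{stretch} give
\[
J|dw|^p_{\tilde g}=\rho\,|du+u\,d\log a|^p_{\tilde g}\le e^{-\alpha\gamma-\omega+C/L}\big(|du|_g^p+C\beta|u|^p\big).
\]
Write $\theta=\gamma+\omega$ and $\sigma=\frac14\min\{\alpha,1\}$. Since $e^{-x}\le 1-x/2$ on $[0,1]$,
\begin{equation}\label{grad}
J|dw|^p_{\tilde g}\le(1-2\sigma\theta+C/L)|du|_g^p+C\beta|u|^p.
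\end{equation}
On the other hand, $J|w|^p=\rho|u|^p\ge(1+2\alpha\gamma-C\omega)|u|^p$. Subtracting, we get
\begin{equation}\label{gain}
\begin{split}
J\big(|dw|^p_{\tilde g}-|w|^p\big)\le{}&(1-2\sigma\theta+C/L)|du|_g^p-(1-C/L)|u|^p\\
&+\big(C_0(\eps\gamma+\omega)-2\alpha\gamma\big)|u|^p
\end{split}
\end{equation}
for some $C_0=C_0(n,p,K)$. We now fix $\eps$ so that, in addition, $C_0\eps\le\alpha$. Then the last term in \eqref{gain} is non-positive where $\omega\le\eps\gamma$, and it is at most $C_0\theta|u|^p$ everywhere.

\emph{Step 3: Cutting off.} Put
\[
\chi=\min\{1,(\dist(\cdot,\bd P)-2)_+\},\qquad Z=\{\dist(\cdot,\bd P)\le3\}\cup\{\omega>\eps\gamma\}.
\]
We claim that, almost everywhere in $P$,
\begin{equation}\label{point}
\begin{split}
J\big(|d(\chi w)|^p_{\tilde g}-|\chi w|^p\big)\le{}&(1+C/L)|du|_g^p-(1-C/L)|u|^p\\
&+\theta\big(C\one_Z|u|^p-\sigma|du|_g^p\big).
\end{split}
\end{equation}
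Where $\dist(\cdot,\bd P)>3$, this follows from \eqref{gain}. Elsewhere $\theta\ge\gamma_0$ by (d). There we apply \eqref{elem} with $t$ determined by $(1+t)^{p-1}=1+\sigma\gamma_0$, and then \eqref{grad}, to get
\[
J|d(\chi w)|^p_{\tilde g}\le(1+\sigma\theta)J|dw|^p_{\tilde g}+C|u|^p\le(1-\sigma\theta+C/L)|du|_g^p+C|u|^p.
\]
As $|u|^p\le\gamma_0^{-1}\theta|u|^p$ in this region, the claim follows.

\emph{Step 4: Imposing constraints.} Let $h$ be the reciprocal of a large integer. Let $\Lambda u$ be the list of the integrals $\int_{P\cap Q}u\,dx$, where $Q$ runs over the cubes of the grid $h\Z^n$ that meet $Z$. The set $\{\dist(\cdot,\bd P)\le3\}$ lies in at most $K$ slabs of width $3$. Together with (e), this shows that there are at most $Ch^{-n}L^{n-1}$ such cubes. Each $P\cap Q$ is convex, and by (c) the function $\theta$ varies on it by a factor of at most $e^{\sqrt n}$. So if $\Lambda u=0$, then \eqref{poin} gives
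\[
\int_Z\theta|u|^p\le Ch^p\int_P\theta|du|_g^p,\qquad \int_Z|u|^p\le Ch^p\int_P|du|_g^p,
\]
with all integrals taken with respect to $d\vol_g$. Fix $h=h(n,p,K)$ so small that, whenever $\Lambda u=0$, the last term of \eqref{point} has non-positive integral and $\int_Z|u|^p\le\frac12\int_P|du|_g^p$.

Define $Gu=(\chi w)\circ\Phi^{-1}$, extended by zero. The support of $\chi$ is at distance at least $2$ from $\bd P$, and $\Phi$ moves points by at most $1$. Hence $G$ is a bounded linear map $W^{1,p}(P)\to W^{1,p}_0(P)$. Let $u\in\A_P(1)\cap\ker\Lambda$. Integrating \eqref{point} and using $\int_P|du|_g^p<\int_P|u|^p$, we obtain
\[
\int_P\big(|d(Gu)|_g^p-|Gu|^p\big)\le\frac CL\int_P|u|^p.
\]
Moreover,
\[
\int_P|Gu|^p\ge\int_{P\setminus Z}\rho|u|^p\ge\frac14\int_P|u|^p>0.
\]
Thus $Gu\in\A^0_P(1+C/L)$, and Lemma \ref{codim} yields \eqref{goal}.
\end{proof}

\section{The Remainder on Polytopes}

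Here the metric is Euclidean. We need an estimate for the remainder that is uniform over all $K$-polytopes, including thin ones. We begin by removing the frequency shift from Proposition \ref{key}.

\begin{lem}\label{flatND}
If $P$ is a $K$-polytope, then $N_P(\mu)-N^0_P(\mu)\le C(1+\mu)^{n-1}$.
\end{lem}

\begin{proof}
Let $s$ be the frequency shift in Proposition \ref{key}. By Lemma \ref{crude} we may take $\mu>s$. Place the origin in $P$ and let $t=1-s/\mu$. Then $P$ is partitioned by $tP$ and the interiors of the convex sets $\{\tau x:\, x\in F,\ t<\tau<1\}$, where $F$ runs over the facets. Each of the latter sets lies in a slab of width $Ks/\mu$. So \eqref{brack} and Lemma \ref{crude} give
\[
N_P(\mu)\le N_{tP}(\mu)+C(1+\mu)^{n-1}=N_P(\mu-s)+C(1+\mu)^{n-1}.
\]
Now apply Proposition \ref{key} at the frequency $\mu-s$.
\end{proof}

By this lemma and \eqref{brack}, $R_P$ is additive up to $O((1+\mu)^{n-1})$ under partitions into boundedly many $K$-polytopes. The next proof exploits this through polynomiality and reciprocity under dilations, which are classical for exactly additive functions of polytopes; see McMullen \cite{Mc}.

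\begin{prop}\label{poly}
If $P$ is a $K$-polytope, then $|R_P(\mu)|+|R^0_P(\mu)|\le C(1+\mu)^{n-1}$.
\end{prop}

\begin{proof}
The barycentric subdivision of $P$ has boundedly many simplices. By \eqref{brack} and Lemmas \ref{crude} and \ref{flatND}, it therefore suffices to bound $R_P(\mu)$ when $P$ is a simplex and $\mu\ge1$. Choose affine coordinates in which $P=\{x_i>0,\ \sum x_i<1\}$, and let
\[
P_j=\Big\{x\in(0,1)^n:\, j-1<\sum x_i<j\Big\},\qquad 1\le j\le n.
\]
The point reflection $x\mapsto(1,\dots,1)-x$ is a Euclidean isometry, whatever the affine coordinates are. It exchanges $P_j$ and $P_{n+1-j}$, so these have the same remainder.

For an integer $k\ge1$, the simplex $kP$ is partitioned by the translates $z+P_j$ with $z\in\Z_{\ge0}^n$ and $\sum z_i\le k-j$. For each $j$ there are $\binom{k+n-j}{n}$ of them. Hence, for $1\le k\le 2^n$,
\begin{equation}\label{ehr}
R_P(k\mu)=R_{kP}(\mu)=q_\mu(k)+O(\mu^{n-1}),
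\end{equation}
where
\[
q_\mu(k)=\sum_{j=1}^n\binom{k+n-j}{n}R_{P_j}(\mu).
\]
This is a polynomial in $k$ of degree at most $n$. The identity $\binom{-k+n-j}{n}=(-1)^n\binom{k+j-1}{n}$ and the symmetry $j\leftrightarrow n+1-j$ show that $q_\mu(-k)=(-1)^nq_\mu(k)$. In particular, $q_\mu$ has no term of degree $n-1$.

Let $\mathcal D$ be the operator $\mathcal Df(\mu)=f(2\mu)$, and let $\Pi(z)=\sum_{i=0}^n\pi_iz^i$ be the product of the factors $z-2^j$ over $0\le j\le n$, $j\ne n-1$. Then $\sum_i\pi_iq_\mu(2^i)=0$, so \eqref{ehr} gives
\[
|\Pi(\mathcal D)R_P(\mu)|\le C\mu^{n-1}\qquad\text{for }\mu\ge1.
\]
We remove the factors of $\Pi$ one at a time. Let $f$ be obtained by applying some of them to $R_P$. Then $|f|\le C$ on $[1,2]$ by Lemma \ref{crude}, and $f=o(\mu^n)$ by Theorem \ref{weyl} and Lemma \ref{flatND}. Suppose that $|(\mathcal D-2^j)f|\le C\mu^{n-1}$ on $[1,\infty)$, and put $F=\mu^{1-n}|f|$. If $j\le n-2$, then $F(2\mu)\le\frac12F(\mu)+C$, and iterating from $[1,2]$ shows that $F\le C$. If $j=n$, then $F(\mu)\le\frac12F(2\mu)+C$. Iterating this and using $2^{-m}F(2^m\mu)\to0$ again shows that $F\le C$. After $n$ steps we reach $|R_P(\mu)|\le C\mu^{n-1}$.
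\end{proof}

\section{Short Windows on a Nearly Flat Simplex}\label{simp}

Replacing a metric of oscillation $\delta$ by a constant one produces an error $\delta\mu^n$ in the counting function. The next proposition shows that, for a window of length $s$, the corresponding error is only $\delta s(\mu+s)^{n-1}$.

\begin{prop}\label{window}
There is $\delta_0=\delta_0(n,p,K)>0$ such that the following holds. Let $S$ be a simplex that is a $K$-polytope, and let $g$ be a $K$-metric on $S$ with Lipschitz constant at most $\delta\le\delta_0$. Then for all $\mu,s\ge0$,
\begin{gather}
N_{S,g}(\mu)-N^0_{S,g}(\mu)\le C(1+\mu)^{n-1},\label{w1}\\
|R_{S,g}(\mu+s)-R_{S,g}(\mu)|\le C(1+\mu+s)^{n-1}(1+\delta s).\label{w2}
\end{gather}
\end{prop}

\begin{proof}
Place a vertex of $S$ at the origin. Let $0\le a<b$ and $t=a/b$. The set $F=S\setminus t\cl S$ is a convex polytope with at most $n+2$ facets, and its volume in the constant metric $g(0)$ is $1-t^n$ times that of $S$. Proposition \ref{poly} applies to $g(0)$ after a linear change of variables. Since $g=g(0)+O(\delta)$, it follows from \eqref{metric} that both $N_{F,g}(b)$ and $N^0_{F,g}(b)$ equal
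\begin{equation}\label{frustum}
c\vol_g(S)(b^n-a^n)+O\big((1+b)^{n-1}(1+\delta(b-a))\big).
\end{equation}

If $a>0$, then scaling gives $N_{tS,g}(b)=N_{S,g_t}(a)$, and likewise for $N^0$, where $g_t(x)=g(tx)$. We have $|g_t-g|\le K\delta(1-t)$ and $a(1-t)\le b-a$. So by \eqref{metric} and \eqref{brack} there is a number $\kappa=C\delta$ such that, in the metric $g$,
\begin{equation}\label{two}
\begin{split}
N_S(b)&\le N_S\big(a+\kappa(b-a)\big)+N_F(b),\\
N^0_S(b)&\ge N^0_S\big(a-\kappa(b-a)\big)+N^0_F(b).
\end{split}
\end{equation}
Choose $\delta_0$ so that $\kappa\le1/2$.

Put $\mathcal E=(1+\mu+s)^{n-1}(1+\delta s)$. We claim that
\begin{equation}\label{oneside}
R_S(\mu+s)\le R_S(\mu)+C\mathcal E,\qquad R^0_S(\mu+s)\ge R^0_S(\mu)-C\mathcal E.
\end{equation}
If $s\ge\mu$, then \eqref{frustum} with $a=0$ shows that all four remainders are $O(\mathcal E)$. If $0<s<\mu$, take $b=\mu+s$. Use $a=b-s/(1-\kappa)$ in the first line of \eqref{two} and $a=b-s/(1+\kappa)$ in the second. In each case $a>0$, the first term on the right is evaluated at $\mu$, and
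\[
b-a\le2s,\qquad |a-\mu|\le2\kappa s.
\]
Hence $b^n-a^n=b^n-\mu^n+O(\mathcal E)$, and \eqref{oneside} follows from \eqref{frustum}.

Let $s_0$ be the frequency shift in Proposition \ref{key}. For $\mu\ge s_0$, the first inequality in \eqref{oneside} and that proposition give
\[
N_S(\mu)\le N_S(\mu-s_0)+C(1+\mu)^{n-1}\le N^0_S(\mu)+C(1+\mu)^{n-1}.
\]
This proves \eqref{w1}, since the case $\mu<s_0$ is covered by Lemma \ref{crude}. Finally, \eqref{w1} allows us to replace $R^0_S$ by $R_S$ in the second inequality of \eqref{oneside}, and \eqref{w2} follows.
\end{proof}

\section{Short Windows on Compact Manifolds}

Let $(X^n,g)$ be smooth and compact, possibly with boundary. Constants may now depend on $(X,g)$ and $p$. Fix the model simplex
\[
S=\{x\in\R^n:\, 1>x_1>\dots>x_n>0\}.
\]
A simplex of size $1/k$ with geodesic edges is flat up to a relative error $O(k^{-2})$. This is familiar from piecewise flat approximation, as in \cite{CMS}. We prove the version that we need by bending a linear subdivision with a piecewise quadratic map, in the manner of isoparametric finite elements.

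\begin{lem}\label{tri}
There are constants $K$, $C$ and $k_0$ such that, for every integer $k\ge k_0$, the interior of $X$ has a partition $U_1,\dots,U_m$ with $m\le Ck^n$ and the following property. Each $(U_i,g)$ is isometric to $(S,k^{-2}g_i)$, where $g_i$ is a $K$-metric on $S$, and the Lipschitz constants $\delta_i$ of the $g_i$ satisfy
\[
\max_i\delta_i\le C/k,\qquad \sum_i\delta_i\le Ck^{n-2}.
\]
\end{lem}

\begin{proof}
The manifold has a finite smooth triangulation (\cite{Mu}, Theorem 10.6). We treat its $n$-simplices separately, so it suffices to partition $S$ equipped with a metric $g$ that is smooth on $\cl S$. The hyperplanes $kx_i\in\Z$ and $k(x_i-x_j)\in\Z$ triangulate $\cl S$ into $k^n$ simplices congruent to $k^{-1}\cl S$. At most $Ck^{n-1}$ of them touch $\bd S$.

For each vertex $v$ of this subdivision, let $b_v$ be the piecewise affine function that is $1$ at $v$ and $0$ at the other vertices. For an edge $e$, let $\Gamma_e\colon\R^n\times\R^n\to\R^n$ be the symmetric bilinear map given by the Christoffel symbols of $g$ at the midpoint of $e$. Define
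\[
f(x)=x+\frac12\sum_{e=[v,v']\not\subset\bd S}b_v(x)\,b_{v'}(x)\,\Gamma_e(v-v',v-v').
\]
This map is continuous and fixes $\bd S$ pointwise. On each small simplex $\tau$ it is a quadratic polynomial with
\[
|f(x)-x|\le Ck^{-2},\qquad |Df-I|\le Ck^{-1},\qquad |D^2f|\le C.
\]
Extend $f$ by the identity outside $S$. For large $k$ the map $f-\operatorname{id}$ is a contraction of $\R^n$. Therefore $f$ is a bi-Lipschitz homeomorphism of $\R^n$, and it maps $S$ onto $S$. The images of the open small simplices form our partition.

On every $\tau$ we have $|D(f^*g)|\le C$. Suppose that $\tau$ does not touch $\bd S$. Let $v_0,\dots,v_n$ be its vertices and let $\Gamma$ denote the Christoffel symbols at $v_0$. For $x\in\tau$,
\[
\sum_{i<j}b_{v_i}(x)b_{v_j}(x)\Gamma(v_i-v_j,v_i-v_j)=\sum_ib_{v_i}(x)\Gamma(v_i,v_i)-\Gamma(x,x).
\]
The first term on the right is affine, and $\Gamma_e=\Gamma+O(1/k)$ for the edges of $\tau$. Hence $D^2f=-\Gamma+O(1/k)$ on $\tau$. It follows that
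\[
\bd_l(f^*g)_{ij}=\big(\bd_lg_{ij}-g_{qj}\Gamma^q_{li}-g_{iq}\Gamma^q_{lj}\big)(v_0)+O(1/k)=O(1/k).
\]
Now identify each $\tau$ with $k^{-1}S$ by a Euclidean isometry and dilate by $k$. The Lipschitz constant of the coefficients becomes $O(k^{-1})$ if $\tau$ touches $\bd S$, and $O(k^{-2})$ otherwise. Summing over $\tau$ completes the proof.
\end{proof}

In the notation of Section 2, the main theorem reads as follows.

\begin{customthm}{A}
For $\mu\ge0$ and $s\ge1$, both $R=R_X$ and $R=R^0_X$ satisfy
\[
|R(\mu+s)-R(\mu)|\le Cs^{1/3}(\mu+s)^{n-1}.
\]
Moreover, $0\le N_X(\mu)-N^0_X(\mu)\le C(1+\mu)^{n-1}$.
\end{customthm}

\begin{proof}
Increase $K$ and $k_0$ so that Proposition \ref{window} applies to all the metrics $g_i$ of Lemma \ref{tri}, and let $k\ge k_0$. By scaling, $N_{U_i}(\mu)=N_{S,g_i}(\mu/k)$, and similarly for $N^0$ and the remainders. So \eqref{brack} and \eqref{w1} show that, for both choices of $R$ and all $\mu\ge 0$,
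\begin{equation}\label{local}
R(\mu)=\sum_iR_{S,g_i}(\mu/k)+O\big(k^n(1+\mu/k)^{n-1}\big).
\end{equation}
Taking $k=k_0$ proves the second assertion. Next, apply \eqref{local} at $\mu$ and at $\mu+s$ with the same $k$, and use \eqref{w2}. This gives
\begin{align*}
|R(\mu+s)-R(\mu)|&\le C\Big(1+\frac{\mu+s}{k}\Big)^{n-1}\Big(k^n+\frac sk\sum_i\delta_i\Big)\\
&\le C(k+\mu+s)^{n-1}\Big(k+\frac{s}{k^2}\Big).
\end{align*}
The choice $k=k_0+\lceil s^{1/3}\rceil$ proves the first assertion.
\end{proof}

\begin{proof}[Proof of Corollary B]
Part (i) is the case of a window starting at $0$, since $N(0)=0$. Part (ii) follows from $(\mu+s)^n-\mu^n\ge s(\mu+s)^{n-1}$. The multiplicity bound is the case $s=1$ of Theorem A. Finally, by (ii) there is a fixed $s$ for which every window $[\mu,\mu+s)$ contains a frequency, and this bounds the gaps.
\end{proof}

\begin{rem}
If $g$ is only Lipschitz, take $f=\operatorname{id}$ in Lemma \ref{tri}. Then $\sum\delta_i\le Ck^{n-1}$, and the choice $k=k_0+\lceil s^{1/2}\rceil$ gives Theorem A with $s^{1/2}$ in place of $s^{1/3}$. So the Weyl law in all windows of diverging length, and Corollary B(iii), remain true for Lipschitz metrics.
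\end{rem}

\section{The Remainder on Smooth Domains}

Courant's logarithm comes from filling a domain with cubes of about $\log\mu$ different sizes. Proposition \ref{poly} lets us use cubes truncated by hyperplanes. A truncated cube of size $h$ follows the boundary to within $O(h^2)$, so about $\log\log\mu$ sizes are enough.

\begin{proof}[Proof of Theorem C]
Choose a smooth function $\varrho$ on $\R^n$ that is positive in $U$, negative outside $\cl U$, equal to the signed distance near $\bd U$, and constant outside a ball. Let $h_j=2^{-2^j}$ for $j\ge0$, so that $h_{j+1}=h_j^2$. For large $\mu$, let $m$ be the first index with $h_m^2\le1/\mu$. Then $m\le C\log\log\mu$, and $h_j>1/\mu$ for $j\le m$.

On each half-open cube of the grid $h_j\Z^n$, let $\varrho_j$ be the first order Taylor polynomial of $\varrho$ at the center. Then $|\varrho_j-\varrho|\le Bh_j^2$ for a constant $B$. Let $\tau$ be either $0$ or $3B/\mu$, and put $V_j=\{\varrho_j+\tau>2Bh_j^2\}$. Then
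\[
\{\varrho+\tau>3Bh_j^2\}\subset V_j\subset\{\varrho+\tau>Bh_j^2\}.
\]
It follows that the $V_j$ increase with $j$ and lie in a fixed ball, and that $V_j\setminus V_{j-1}\subset\{|\varrho|\le3Bh_j\}$ for $1\le j\le m$. Set $V_{-1}=\emptyset$. For $0\le j\le m$, the set $V_j\setminus V_{j-1}$ therefore meets at most $Ch_j^{1-n}$ cubes of the grid $h_j\Z^n$. Within each cube it is cut out by at most two affine inequalities. So up to a null set its part in the cube is empty or a convex polytope $P$ with at most $2n+2$ facets. By Proposition \ref{poly} and scaling,
\[
|R_P(\mu)|+|R^0_P(\mu)|\le C(h_j\mu)^{n-1}.
\]
These polytopes partition the interior $V$ of $V_m$. Hence \eqref{brack} gives
\[
|R^0_V(\mu)|\le C(m+1)\mu^{n-1}.
\]
If $\tau=0$ then $V\subset U$, and if $\tau=3B/\mu$ then $U\subset V$. In both cases $\vol(V)=\vol(U)+O(1/\mu)$. Since $N^0$ increases with the domain, $R^0_U(\mu)=O(\mu^{n-1}\log\log\mu)$. The Neumann estimate follows from the second assertion of Theorem A.

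For the last statement, let $U$ be the unit ball. If $\eps>0$ is small and $\mu\ge1$, then integrating along radii shows that every $u\in W^{1,p}_0(U)$ satisfies $\int|Du|^p\ge\mu^p\int|u|^p$ over the shell $1-\eps/\mu<|x|<1$. So restriction maps $\A^0_U(\mu)$ into $\A_{(1-\eps/\mu)U}(\mu)$, and thus $N^0_U(\mu)\le N_U(\mu-\eps)$. This means that
\[
R_U(\mu-\eps)-R^0_U(\mu)\ge c\vol(U)\big(\mu^n-(\mu-\eps)^n\big),
\]
and the two remainders cannot both be $o(\mu^{n-1})$.
\end{proof}

\section{Construction of the Almost Convex Function}\label{cons}

We finish by proving Lemma \ref{convex}. Within distance about $T$ of a facet, we use a function that is quadratic in the tangential variables between walls spaced $T^{5/4}$ apart. The exponent $5/4$ exceeds $1$, which makes the areas of the walls summable over the scales $T$. It is less than $3/2$, which makes the third derivatives small between the walls.

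\begin{proof}[Proof of Lemma \ref{convex}]
We first work with one facet. Choose orthonormal coordinates $(t,y)\in\R\times\R^{n-1}$ in which the facet lies in $\{t=0\}$ and $P\subset\{t>0\}$. Let $T_0$ be a large number depending only on $n$, $K$ and $\eps$. In this proof the constants $C$ depend only on $n$.

Fix smooth functions $\eta$ and $\psi$ on $[0,\infty)$ as follows. The function $\eta$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The function $\psi$ is convex, satisfies $\psi''\ge1$ on $[0,2]$, and vanishes on $[3,\infty)$.

Let $T\ge T_0$ and $r=T^{5/4}$. Take the $r$-periodic function on $\R$ that equals $\frac12(z-r/2)^2$ on $[0,r]$, and convolve it with a fixed mollifier supported in $[-1,1]$. The result $q$ satisfies $|q|\le r^2$ and $|q'|+|q''|+|q'''|\le Cr$, and $q''=1$ at distance more than $1$ from $r\Z$. Put $w(y)=\sum_iq(y_i)$ and define
\begin{gather*}
\phi_T(t,y)=\eta(t/T)^2w(y)+Br^2\psi(t/T),\\
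W_T=\{(t,y):\, 0\le t\le3T,\ \dist(y_i,r\Z)\le1\text{ for some }i\},
\end{gather*}
where $B=B(n)$ is chosen below. The function $\phi_T$ vanishes for $t\ge3T$. Outside the walls $W_T$, its Hessian in the direction $(\tau,\zeta)$ is
\begin{align*}
&\eta^2|\zeta|^2+\frac{4\eta\eta'}{T}\,\tau\,Dw\cdot\zeta+\frac{(\eta^2)''w+Br^2\psi''}{T^2}\,\tau^2\\
&\qquad\ge\frac12\eta^2|\zeta|^2+\frac{r^2}{T^2}\big(B\psi''-C_1\one_{\{t\le2T\}}\big)\tau^2,
\end{align*}
with $C_1$ independent of $B$. Take $B=C_1+1$. Then $D^2\phi_T\ge\frac12\one_{\{t\le T\}}I$ outside $W_T$. There we also have
\[
|D^3\phi_T|\le C\big(T^{-1}+rT^{-2}+r^2T^{-3}\big)\le CT^{-1/2}.
\]
On the whole half-space, the derivatives of $\phi_T$ of orders one, two and three are at most $C(r+r^2/T)\le CT^{3/2}$. So for $T_0$ large,
\begin{equation}\label{block}
\begin{gathered}
|D\phi_T|+|D^2\phi_T|\le T^2,\qquad D^2\phi_T\ge\big(\tfrac12\one_{\{t\le T\}}-T^2\one_{W_T}\big)I,\\
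|D^3\phi_T|\le CT^{-1/2}\one_{\{t\le3T\}}+T^2\one_{W_T}.
\end{gathered}
\end{equation}

Let $\mathcal T$ be the possibly empty set of numbers $4^jT_0$, $j\ge0$, that do not exceed $\sqrt L$. Write $d_T=\dist(\cdot,W_T)$ and define
\[
\phi=\sum_{T\in\mathcal T}T^{-3}\phi_T,\qquad \gamma=\frac12(4T_0+4t)^{-3},\qquad \omega=\sum_{T\in\mathcal T}T^{-1}e^{-d_T}.
\]
Then $|D\phi|+|D^2\phi|+\gamma+\omega\le C/T_0\le\eps/K$. Also $|D\gamma|\le3\gamma/T_0$ and $|D\omega|\le\omega$, which gives (c). For $t\le3$ we have $\gamma\ge\gamma_0:=\frac12(4T_0+12)^{-3}$.

To check (b) at a point $(t,y)$, let $T$ be the least number of the form $4^jT_0$, $j\ge 0$, with $T\ge t$. Then $T\le4T_0+4t$, so $\gamma\le\frac12T^{-3}$. Either $T\in\mathcal T$, or $T>\sqrt L$ and $\gamma\le1/L$. In both cases \eqref{block} gives
\[
D^2\phi\ge(\gamma-\omega-1/L)I.
\]
Next, every $T\in\mathcal T$ with $t\le3T$ satisfies $T\ge(T_0+t)/4$. Summing a geometric series, we find that
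\[
|D^3\phi|\le C(T_0+t)^{-7/2}+\omega\le CT_0^{-1/2}\gamma+\omega\le\eps\gamma+\omega.
\]

For (e), consider a point at which $d_T>T^{1/8}$ for all $T\in\mathcal T$. For each such $T$ we have $T_0+t\le4T+d_T\le5d_T^8$. Therefore
\[
\frac\omega\gamma\le C\sum_{T\in\mathcal T}T^{-1}d_T^{24}e^{-d_T}\le\frac C{T_0}\le\eps.
\]
So $\{\omega>\eps\gamma\}$ is covered by the sets $\cl P\cap\{d_T\le T^{1/8}\}$. Since $r\le L$, each of these lies in at most $CL/r$ boxes having one side of length $4T$, one of length $4T^{1/8}$, and $n-2$ of length $L$. It thus meets at most
\[
C\,\frac Lr\,T^{9/8}L^{n-2}=CT^{-1/8}L^{n-1}
\]
unit cubes. The sum of these bounds over $T\in\mathcal T$ is at most $CL^{n-1}$.

Finally, add up the functions $\phi$, $\gamma$ and $\omega$ belonging to the facets of $P$, of which there are at most $K$. Properties (a), (b) and (c) follow by summation. Property (d) holds because a point within distance $3$ of $\bd P$ has $t\le3$ for some facet. If the sums satisfy $\omega>\eps\gamma$ at a point, then so do the functions of some facet, and this gives (e).
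\end{proof}

\end{document}
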